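\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\hur}{\operatorname{hur}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\Stop}{\mathcal S^{\mathrm{top}}}

\begin{document}

\title{Undecidability of the homeomorphism problem within a homotopy type for free abelian fundamental groups}
\author{Claude}
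\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nabutovsky and Weinberger showed that a closed simply connected manifold of dimension at least five can be recognized algorithmically among simply connected manifolds. We ask whether a closed manifold with free abelian fundamental group can at least be recognized among the manifolds homotopy equivalent to it. Its structure set is a finitely generated abelian group, so the issue is the action of the self-homotopy equivalences. The answer is no. In every dimension $n\ge 11$ we construct a closed manifold with fundamental group $\Z^{16}$ for which no algorithm decides whether a given tangentially simple homotopy equivalent manifold is homeomorphic to it. The main step realizes every finitely generated subgroup of $GL_k(\Z)$ as the group of those automorphisms of a free abelian fundamental group which are induced by self-homotopy equivalences.
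\end{abstract}

\setcounter{section}{-1}
\section{Introduction and Statement of Results}

This paper is concerned with the question whether an algorithm can sort the manifolds of one fixed homotopy type into homeomorphism classes. We are interested in fundamental groups for which both the group theory and the surgery theory are completely understood.

\begin{convention}
Unless we say otherwise, manifolds are smooth, compact, connected and oriented. Homeomorphisms and diffeomorphisms are allowed to reverse the orientation. A manifold is handed to an algorithm as a finite simplicial complex which triangulates it.
\end{convention}

\begin{definition}[Recognizable manifold]
A closed manifold $M$ is \emph{recognizable within its homotopy type} if there is an algorithm which, given a closed manifold known to be homotopy equivalent to $M$, decides whether it is homeomorphic to $M$.
\end{definition}

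It makes no difference whether a homotopy equivalence is part of the input, since one can be found by exhaustive search.

\begin{remark}[Relation to the work of Markov and Nabutovsky--Weinberger]
Markov's theorem \cite{Markov} that the homeomorphism problem is unsolvable is proved by varying the fundamental group; see \cite{FHK} for a recent account. For closed simply connected manifolds of dimension $\ge5$ the problem is solvable \cite[Theorem~1]{NW}, and for dimension $4$ see \cite{Bastl}.

Nabutovsky and Weinberger also found manifolds which are not recognizable within their homotopy type, even among tangentially simple homotopy equivalent manifolds \cite[Theorem~2]{NW}. Their fundamental groups come from \cite{BDM} and have a homology group with unsolvable word problem, so that already equality in the structure set is undecidable. They point out that nothing like arithmeticity is known for the self-homotopy equivalences of non-simply connected manifolds, and their construction is designed to avoid this difficulty. In a footnote they single out free abelian fundamental groups as a case which calls for analysis. Their discussion leaves the following problem open.
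\end{remark}

\begin{problem}[Recognition for free abelian fundamental groups]\label{prob}
Is every closed manifold of dimension $\ge5$ with free abelian fundamental group recognizable within its homotopy type?
\end{problem}

We approach it by the strategy of Kreck and L\"uck \cite{KL}. The homeomorphism types of manifolds homotopy equivalent to $M$ are the orbits of the self-homotopy equivalences of $M$ on the structure set $\Stop(M)$. One gets hold of $\Stop(M)$ through the assembly map, identifies elements by explicitly constructed self-homotopy equivalences, and separates orbits by means of $L$-classes. Kreck and L\"uck consider the equivalences which induce the identity on $\pi_1$ and ask when there is only one orbit. We admit all equivalences and prescribe the orbits.

If $\pi_1(M)$ is free abelian, then $\Stop(M)$ is a finitely generated abelian group by the surgery exact sequence. So the mechanism of \cite[Theorem~2]{NW} is not available. Nevertheless the answer to Problem~\ref{prob} is negative.

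\begin{theorem}[Fundamental group $\Z^{16}$]\label{thm:main}
Let $F\to Q$ be an epimorphism from the free group of rank two onto a finitely presented group, and let $n\ge11$. Then there are closed stably parallelizable $n$-manifolds $M_w$, for $w\in F$, with fundamental group $\Z^{16}$ and the following properties:
\begin{enumerate}
\item Any two of them are tangentially simple homotopy equivalent;
\item A triangulation of $M_w$ can be computed from $w$;
\item If $w$ and $w'$ have the same image in $Q$, then $M_w$ and $M_{w'}$ are diffeomorphic. Otherwise they are not homeomorphic.
\end{enumerate}
In particular, for every $n\ge 11$ there is a closed $n$-manifold with fundamental group $\Z^{16}$ which is not recognizable within its homotopy type.
\end{theorem}

This follows from two realization results. For both of them let $R\neq0$ be a ring with unit whose additive group is free abelian of finite rank, and put
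\[
\pi=R\oplus R .
\]
We regard the group of units $R^\times$ as a subgroup of $\Aut(\pi)$ by $g(x,y)=(gx,gy)$.

\begin{theorem}[Realizing groups of automorphisms]\label{thm:real}
Let $\Gamma\subseteq R^\times$ be a finitely generated subgroup and let $n\ge11$. Then there is a closed stably parallelizable $n$-manifold $P$ with $\pi_1(P)=\pi$ such that the following are equivalent for $\psi\in\Aut(\pi)$:
\begin{enumerate}
\item $\psi$ is induced by a self-homotopy equivalence of $P$;
\item $\psi$ is induced by an orientation preserving diffeomorphism of $P$;
\item $\psi$ lies in $\Gamma$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Realizing orbits in the structure set]\label{thm:orb}
Let $j\in\{6,7,8,9\}$ be congruent to $n+1$ modulo $4$. The manifold $P$ of Theorem~\ref{thm:real} can be chosen such that there are simple homotopy equivalences $f_x\colon P_x\to P$, for $x\in H_j(\pi;\Z)=\Lambda^j\pi$, which are normally bordant to the identity and satisfy:
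\begin{enumerate}
\item The $f_x$ represent pairwise distinct elements of $\Stop(P)$;
\item If $y\in\pm\Gamma x$, then $P_x$ and $P_y$ are diffeomorphic. Otherwise they are not homeomorphic;
\item For each fixed $x_0$, a triangulation of $P_{\psi x_0}$ can be computed from $\psi\in\Aut(\pi)$.
\end{enumerate}
\end{theorem}

Thus equality in $\Stop(P)$ is trivial to decide within this family. All the undecidability comes from the self-homotopy equivalences.

\begin{remark}[Relation to arithmeticity]
The algorithm of \cite[Theorem~1]{NW} rests on the arithmeticity of the group of self-homotopy equivalences of a simply connected finite complex \cite{Sullivan,Wilkerson}, and on the solution of the orbit problem for arithmetic groups \cite{GS}. For fundamental group $\Z$ the group of self-homotopy equivalences need not be finitely generated \cite{FK}. This does not exclude that it acts on the finitely generated groups $H_*(M)$ and $\Stop(M)$ in a tame way. Theorem~\ref{thm:real} for $R=M_k(\Z)$ shows that, for free abelian fundamental groups, its image in $\Aut(H_1(M))$ can be any finitely generated subgroup of $GL_k(\Z)$, embedded diagonally in $GL_{2k^2}(\Z)$.
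\end{remark}

\begin{remark}[Origin of the methods]
The new ingredient is the complex of Section~\ref{sec:complex}. Its triple Whitehead products correspond to triangles in the ``plane'' $R\oplus R$, and its relations turn one side of a triangle about a vertex. The resulting right action of $\Gamma$ on the sizes of triangles commutes with the left action of $R^\times$ on the complex.

Computing with iterated commutators over an abelian group of operators goes back to Kharlampovich \cite{Kh}. The subgroups $\Gamma$ used for Theorem~\ref{thm:main} are Mihailova's \cite{Mi}, and they were applied to orbit problems for linear groups in \cite{BMV}. Lemma~\ref{lem:stab} is a form of J.\,H.\,C.~Whitehead's stabilization theorem \cite{JHC}. Changing a manifold without middle-dimensional handles by Wall realization, and detecting the change by higher signatures, is the method of Weinberger's higher $\rho$-invariants \cite{We}, also used in \cite{NW}. We prove the version which we need.
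\end{remark}

\begin{remark}[Remaining cases]
We do not claim that the rank $16$ or the dimension $11$ is optimal. In particular we do not settle Problem~\ref{prob} for $\pi_1=\Z$. Nor do we treat the variant in which the homeomorphism has to induce a given isomorphism of fundamental groups.
\end{remark}

Here is a list of the sections.\\[1mm]
\begin{tabular}{ll}
\ref{sec:complex}. & A Complex Built from Subtori\\
\ref{sec:self}. & Existence and Non-Existence of Self-homotopy Equivalences\\
\ref{sec:man}. & From Complexes to Manifolds\\
\ref{sec:str}. & The Action on the Structure Set\\
\ref{sec:und}. & Undecidability\\
& References
\end{tabular}

\section{A Complex Built from Subtori}\label{sec:complex}

Fix $R$ and $\Gamma$ as in Theorem~\ref{thm:real}, and let $\rho$ be the rank of $R$. Choose pairwise distinct generators $h_0=1,h_1,\dots,h_l$ of $\Gamma$. We write $\pi$ additively and denote the action of $z\in\pi$ on higher homotopy groups by $t^z$. An element $t^z\omega$ is called a \emph{translate} of $\omega$.

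For $u\in R$ put
\[
A_u=\{(x,xu)\mid x\in R\},\qquad A_\infty=0\oplus R .
\]
These are pairwise distinct direct summands of $\pi$ of rank $\rho$, and each is invariant under $R^\times$. If $u$ is a unit, any two of $A_0$, $A_u$, $A_\infty$ are complementary.

Let $e_1,\dots,e_\rho$ be a $\Z$-basis of $R$, and put
\[
(u_1,\dots,u_{\rho+3})=(2,3,4,5e_1,\dots,5e_\rho).
\]
Since $1\notin mR$ for every integer $m\ge2$, these are pairwise distinct non-zero non-units. We use a finite set of \emph{labels} $s$, each with a subgroup $A(s)\subseteq\pi$:
\begin{itemize}
\item labels $a$ and $c$ with $A(a)=A_0$ and $A(c)=A_\infty$;
\item labels $b_0,\dots,b_l$ with $A(b_i)=A_{h_i}$;
\item for each $k=1,\dots,\rho+3$, exactly $k+1$ further labels with subgroup $A_{u_k}$.
\end{itemize}
The labels of the last kind will only serve to restrict the automorphisms of $\pi$.

Let $T=(\pi\otimes\mathbb R)/\pi$ with base point $0$, and let $T_s\subseteq T$ be the subtorus with fundamental group $A(s)$. Let $W$ be obtained from $T$ by gluing in, for each label $s$, a copy of $T_s\times S^2$ along $T_s\times\{*\}$. Denote the class of its sphere $\{0\}\times S^2$ again by $s$. The universal covering $\widetilde W$ is the union of a Euclidean space with one product of an affine subspace and $S^2$ for each label $s$ and each coset of $A(s)$. Hence $\widetilde W$ is homotopy equivalent to a wedge of $2$-spheres, and
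\begin{equation}\label{eq:V}
V:=\pi_2(W)=\bigoplus_s\Z[\pi/A(s)]\cdot s .
\end{equation}

Let $Y'$ be obtained from $W$ by attaching $4$-cells along the following combinations of Whitehead products, where $1\le i\le l$:
\begin{equation}\label{eq:rel}
[a,c],\qquad [a,b_i]-[a,b_0],\qquad [b_i,c]-[b_0,c].
\end{equation}
We choose attaching maps with image in the wedge of the spheres $\{0\}\times S^2$. The group $R^\times$ acts on $T$ and preserves each $T_s$. So it acts on $W$ by pointed homeomorphisms which fix these spheres pointwise. The action extends to $Y'$ by the identity on the new cells, and $g_*(t^zs)=t^{gz}s$.

For $\xi\in R$ put
\[
v(\xi)=\bigl[[a,b_0],\,t^{(\xi,0)}c\bigr]\in\pi_4(W).
\]
We use the same symbol for its images in larger spaces. For $g\in R^\times$ we have
\begin{equation}\label{eq:gv}
g_*v(\xi)=v(g\xi).
\end{equation}
Finally let $Y$ be obtained from $Y'$ by attaching two $5$-cells, along $v(1)$ and along $2v(0)$. Then $Y$ has the homotopy type of a finite $CW$-complex, and $\pi_1(Y)=\pi$ and $\pi_2(Y)=V$.

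\begin{definition}[Triangles]
A \emph{triangle of type $i$} is a triple $\Delta=(\alpha,\beta,\gamma)$ of cosets of $A_0$, $A_{h_i}$ and $A_\infty$. Its \emph{vertices} are the unique points $p\in\alpha\cap\beta$ and $q\in\beta\cap\gamma$. Its \emph{size} is the element $\xi\in R$ with $q-p=(\xi,\xi h_i)$.
\end{definition}

Two triangles of the same type and size differ by a translation. Let $\Delta_p$ and $\Delta_q$ be the triangles of type $0$ obtained from $\Delta$ by replacing $\beta$ with $p+A_1$ and with $q+A_1$, respectively. The first coordinate is constant on $\gamma$, and the second is constant on $\alpha$. Therefore
\begin{equation}\label{eq:turn}
\Delta_p\text{ has size }\xi,\qquad \Delta_q\text{ has size }\xi h_i .
\end{equation}
Let $a_\alpha$, $b_{i,\beta}$, $c_\gamma$ be the basis elements of $V$ which belong to the three cosets, and put $w(\Delta)=[[a_\alpha,b_{i,\beta}],c_\gamma]$. If $\Delta$ has type $0$ and size $\xi$, then $w(\Delta)=t^pv(\xi)$.

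\begin{lemma}\label{lem:move}
For $\xi\in R$ and $h\in\Gamma$, the element $v(\xi h)$ is a translate of $v(\xi)$ in $\pi_4(Y')$.
\end{lemma}

\begin{proof}
It suffices to treat $h=h_i$. Let $\Delta=(\alpha,\beta,\gamma)$ have type $i$ and size $\xi$. The second relation in \eqref{eq:rel}, translated by $p$, gives $w(\Delta)=w(\Delta_p)$.

The cosets $\alpha$ and $\gamma$ meet, so $[a_\alpha,c_\gamma]$ is a translate of $[a,c]$ and vanishes in $\pi_3(Y')$. The Jacobi identity \cite[Chapter~X]{GW} yields
\[
w(\Delta)=-\bigl[[b_{i,\beta},c_\gamma],a_\alpha\bigr],
\]
and the same holds for $\Delta_q$. The third relation in \eqref{eq:rel}, translated by $q$, now gives $w(\Delta)=w(\Delta_q)$. So $w(\Delta_p)=w(\Delta_q)$, and the claim follows from \eqref{eq:turn}.
\end{proof}

\begin{lemma}\label{lem:order}
The order of $v(\xi)$ in $\pi_4(Y)$ is $1$ if $\xi\in\Gamma$, it is $2$ if $\xi=0$, and it is infinite otherwise.
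\end{lemma}

\begin{proof}
By construction and Lemma~\ref{lem:move} we have $2v(0)=0$, and $v(\xi)=0$ for $\xi\in\Gamma$. Let $D$ be the abelian group with one generator $\langle\xi\rangle$ for each orbit $\xi\Gamma\subseteq R$ and with the relations $\langle1\rangle=0$ and $2\langle0\rangle=0$. Then $\langle\xi\rangle$ has the order claimed for $v(\xi)$. So it remains to show that $m\cdot v(\xi)=0$ implies $m\langle\xi\rangle=0$.

By the Bott--Samelson theorem, $H_*(\Omega\widetilde W)$ is the tensor algebra on $V$, with $V$ in degree one. Let $\hur\colon\pi_{k+1}(\widetilde W)\to V^{\otimes k}$ be the Hurewicz map of $\Omega\widetilde W$. For $x,y,z\in V$, Samelson's formula \cite[Chapter~X]{GW} gives
\begin{align*}
\hur[x,y]&=\pm(xy+yx),\\
\hur[[x,y],z]&=\pm\bigl((xy+yx)z-z(xy+yx)\bigr),
\end{align*}
with signs which do not depend on $x,y,z$. Let $I\subseteq V^{\otimes2}$ be generated by the images under $\hur$ of all translates of the elements \eqref{eq:rel}. Let $I'\subseteq V^{\otimes 3}$ be generated by the images of all translates of $v(1)$ and $2v(0)$.

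Up to homotopy, $\widetilde Y$ arises from a wedge of $2$-spheres by attaching $4$-cells and $5$-cells along these translates. By Adams--Hilton \cite{AH}, $H_*(\Omega\widetilde Y)$ is the homology of the tensor algebra on $V$, one generator of degree $3$ for each $4$-cell, and one generator of degree $4$ for each $5$-cell. The differential vanishes on $V$ and sends each other generator, up to sign, to the Hurewicz image of its attaching map. Hence the kernel of $V^{\otimes3}\to H_3(\Omega\widetilde Y)$ is
\[
J=I\otimes V+V\otimes I+I' .
\]

The words of length three in the basis elements of $V$ form a basis of $V^{\otimes3}$. Define $\mu\colon V^{\otimes3}\to D$ by sending $a_\alpha b_{i,\beta}c_\gamma$ to $\langle\xi\rangle$, where $\xi$ is the size of $(\alpha,\beta,\gamma)$, and by sending all other words to zero. Then $\mu$ takes $\hur v(\xi)$ and all its translates to $\pm\langle\xi\rangle$. In particular $\mu(I')=0$.

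Consider a generator of $I\otimes V$. It can involve words on which $\mu$ is non-zero only if it comes from the second relation in \eqref{eq:rel} and its last letter is some $c_\gamma$. Its value is then, up to sign, the difference of the classes of the sizes of a triangle $\Delta$ and of $\Delta_p$. Similarly, a generator of $V\otimes I$ matters only if it comes from the third relation and its first letter is some $a_\alpha$. Its value is then the corresponding difference for $\Delta$ and $\Delta_q$. Both differences vanish by \eqref{eq:turn}. Thus $\mu(J)=0$.

If $m\cdot v(\xi)=0$ in $\pi_4(Y)$, then $m\cdot\hur v(\xi)\in J$, and so $m\langle\xi\rangle=0$.
\end{proof}

\section{Existence and Non-Existence of Self-homotopy Equivalences}\label{sec:self}

In this section we determine which automorphisms of $\pi$ are induced by self-homotopy equivalences of $Y$. Then we reduce the dimension of $Y$ to five.

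\begin{proposition}\label{prop:exist}
Every $h\in\Gamma$ is induced by a self-homotopy equivalence of $Y$.
\end{proposition}

\begin{proof}
By \eqref{eq:gv}, the homeomorphism $h\colon Y'\to Y'$ fixes $2v(0)$ and sends $v(1)$ to $v(h)$. The latter is a translate of $v(1)$ by Lemma~\ref{lem:move}. So $h$ preserves the free homotopy classes of the attaching maps of both $5$-cells, and it extends to a homotopy equivalence $Y\to Y$.
\end{proof}

\begin{proposition}\label{prop:nonexist}
Let $K\to Y$ be a map from a connected $CW$-complex which induces isomorphisms on $\pi_i$ for $i\le4$. If $\psi\in\Aut(\pi)$ is induced by a self-homotopy equivalence $\phi$ of $K$, then $\psi\in\Gamma$.
\end{proposition}

\begin{proof}
We may assume that $\phi$ is pointed. It then induces automorphisms $\phi_*$ of $\pi_i(Y)$ for $2\le i\le4$, which respect Whitehead products and satisfy $\phi_*t^z=t^{\psi z}\phi_*$.

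We first show that $\psi\in R^\times$. Let $A\subseteq\pi$ be a direct summand of rank $\rho$. If $A\ne A(s)$, then $A$ has infinite image in $\pi/A(s)$ and so fixes no non-zero element of $\Z[\pi/A(s)]$. By \eqref{eq:V}, the fixed submodule $V^A$ is therefore a free $\Z[\pi/A]$-module whose rank is the number of labels $s$ with $A(s)=A$. We have $\phi_*(V^A)=V^{\psi A}$, and $A_{u_k}$ is the only summand for which this rank is $k+1$. Hence $\psi(A_{u_k})=A_{u_k}$ for all $k$.

Write $\psi(x,y)=(\psi_{11}x+\psi_{12}y,\ \psi_{21}x+\psi_{22}y)$ with additive maps $\psi_{ik}\colon R\to R$. The invariance of $A_m$ for $m=2,3,4$ gives
\[
\psi_{21}+m(\psi_{22}-\psi_{11})-m^2\psi_{12}=0
\]
for three values of $m$. So $\psi_{12}=\psi_{21}=0$ and $\psi_{11}=\psi_{22}$. The invariance of all $A_{5e_k}$ shows that $\psi_{11}$ is an automorphism of $R$ as a right $R$-module. Thus $\psi$ is left multiplication by a unit $g$.

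In particular $\psi$ preserves every $A(s)$. For $s\in\{a,b_0,c\}$ we have $V^{A(s)}=\Z[\pi/A(s)]\cdot s$, and $\phi_*(s)$ must generate this module. The group ring of a free abelian group has only trivial units, so $\phi_*(s)=\pm t^{z_s}s$ for some $z_s\in\pi$. Let $\tau$ be the size and $p$ the first vertex of the triangle $(z_a+A_0,\ z_{b_0}+A_1,\ z_c+A_\infty)$. Then for all $\xi\in R$
\[
\phi_*v(\xi)=\pm\bigl[[t^{z_a}a,t^{z_{b_0}}b_0],\,t^{z_c+(g\xi,0)}c\bigr]=\pm t^pv(g\xi+\tau).
\]
So $v(\xi)$ and $v(g\xi+\tau)$ have the same order in $\pi_4(Y)$. By Lemma~\ref{lem:order}, the case $\xi=0$ gives $\tau=0$, and then the case $\xi=1$ gives $g\in\Gamma$.
\end{proof}

From now on we replace $Y$ by a homotopy equivalent finite $CW$-complex. Let $X_m$ be the wedge of its $5$-skeleton $Y^{(5)}$ with $m$ copies of $S^5$. Collapsing these spheres gives a map $X_m\to Y$ which induces isomorphisms on $\pi_i$ for $i\le4$.

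\begin{lemma}\label{lem:stab}
If $\psi\in\Aut(\pi)$ is induced by a self-homotopy equivalence $\phi$ of $Y$, then it is induced by one of $X_m$ for all sufficiently large $m$.
\end{lemma}

\begin{proof}
Make $\phi$ cellular. Take two copies $K_0$ and $K_1$ of $Y^{(5)}$. Let $K$ be the union of $K_0$ with the mapping cylinder of $\phi\colon K_0^{(4)}\to K_1$. This is a finite $5$-dimensional complex, and it has a retraction $r\colon K\to K_1$ with $r|_{K_0}=\phi$.

Up to homotopy, $K$ arises from $K_1$ by attaching the $5$-cells of $K_0$ along maps which are nullhomotopic, because $\phi$ extends over these cells. So $K$ is homotopy equivalent relative to $K_1$ to a wedge of $K_1$ with $5$-spheres. Hence $r$ induces isomorphisms on $\pi_i$ for $i\le4$. The same is true for $\phi\colon K_0\to K_1$, and therefore for the inclusion $K_0\to K$.

The finite free $\Z\pi$-complex $C_*(\widetilde K,\widetilde K_0)$ is thus exact below its top degree $5$. So $\pi_5(K,K_0)\cong H_5(\widetilde K,\widetilde K_0)$ is finitely generated stably free. After adding $5$-spheres to $K$ we may assume that it is free. Since $\pi_4(K_0)\to\pi_4(K)$ is injective, a basis lifts to $\pi_5(K)$. The lifts define a map from a wedge of $K_0$ with $5$-spheres to $K$, which induces isomorphisms on $\pi_1$ and on the homology of the universal coverings.

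We obtain homotopy equivalences $X_m\simeq K\simeq X_{m'}$ whose composite induces $\psi$. Comparing Euler characteristics gives $m=m'$. For larger values of $m$, take the wedge with the identity on further spheres.
\end{proof}

We apply this to the finitely many generators $h_i$, using Proposition~\ref{prop:exist}, and fix one $m$ which works for all of them. Put $X=X_m$. Then \emph{every element of $\Gamma$ is induced by a self-homotopy equivalence of the finite $5$-dimensional complex $X$.}

\section{From Complexes to Manifolds}\label{sec:man}

Here we prove Theorem~\ref{thm:real}. The Whitehead group of $\pi$ vanishes \cite{BHS}, so all homotopy equivalences which occur are simple.

An $n$-dimensional \emph{thickening} of a finite connected $k$-complex $K$, where $n\ge k+3$, is a simple homotopy equivalence $\iota\colon K\to N$ to an $n$-manifold with $\pi_1(\partial N)\xrightarrow{\cong}\pi_1(N)$. We use Wall's classification in the stable range \cite[Section~5]{Wall66}. If $n>2k$ and $n\ge6$, and two thickenings $\iota$ and $\iota'$ pull back the stable tangent bundles to isomorphic bundles over $K$, then there is a diffeomorphism $\Phi\colon N\to N'$ with $\Phi\circ\iota\simeq\iota'$.

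\begin{proof}[Proof of Theorem~\ref{thm:real}]
Since $n\ge11$, a $5$-dimensional polyhedron homotopy equivalent to $X$ embeds in $\mathbb R^n$. Let $N_0$ be a smooth regular neighborhood of it. This gives a parallelizable thickening $\iota\colon X\to N_0$ with handles of index $\le5$. Put
\[
N=N_0\times[0,1],\qquad P=\partial N,
\]
with corners smoothed. Then $P$ is the double of $N_0$, and it is stably parallelizable. Interchanging its two halves is an orientation reversing diffeomorphism which induces the identity on $\pi_1$. We call it the \emph{reflection}.

The manifold $N$ arises from a collar of $P$ by attaching handles of index $\ge n-4\ge7$. So $P\to N\simeq X\to Y$ induces isomorphisms on $\pi_i$ for $i\le4$. By Proposition~\ref{prop:nonexist}, (a) implies (c).

Let $h\in\Gamma$, and let $\phi$ be a self-homotopy equivalence of $X$ which induces $h$. Wall's theorem, applied to $\iota$ and $\iota\circ\phi$, gives a diffeomorphism of $N_0$ inducing $h$. Its double is a diffeomorphism of $P$ inducing $h$. After composing with the reflection if necessary, it preserves the orientation. So (c) implies (b). Clearly (b) implies (a).
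\end{proof}

\section{The Action on the Structure Set}\label{sec:str}

This section contains the proof of Theorem~\ref{thm:orb} for the manifold $P=\partial N$ just constructed. Put $d=n+1\ge12$. For a finite oriented $d$-dimensional Poincar\'e complex $Z$ with a map $\kappa\colon Z\to T$, let $\sigma(Z)\in L^d(\Z\pi)$ be the symmetric signature. We need two standard facts.

\begin{enumerate}
\item[(L1)] The quadratic $L$-group $L_d(\Z\pi)$ is finitely generated, and the symmetrization map $\sym\colon L_d(\Z\pi)\to L^d(\Z\pi)$ is a rational isomorphism. The assembly map is a rational isomorphism. Its inverse is an $\Aut(\pi)$-equivariant isomorphism
\[
\lambda\colon L^d(\Z\pi)\otimes\Q\xrightarrow{\ \cong\ }\bigoplus_{i\in\Z}H_{d-4i}(T;\Q),
\]
such that $\lambda(\sigma(Z))=\kappa_*(\mathcal L(Z)\cap[Z])$ whenever $Z$ is a closed topological manifold. Here $\mathcal L$ is the total $L$-class. See \cite{Shaneson} and \cite[Sections~16 and~24]{Ranicki92}.

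\item[(L2)] For a degree one map $Z\to Z'$ over $T$, the difference $\sigma(Z)-\sigma(Z')$ is the class of the symmetric kernel. For a degree one normal map of pairs which is a homotopy equivalence on the boundary, the class of the symmetric kernel is the symmetrization of the surgery obstruction. See \cite[Part~II]{Ranicki80}.
\end{enumerate}

\begin{lemma}\label{lem:gap}
If $Z$ is homotopy equivalent to a finite complex whose cells have dimensions in $[0,5]\cup[d-5,d]$, then $\sigma(Z)=0$.
\end{lemma}

\begin{proof}
We can represent $\sigma(Z)$ by a symmetric Poincar\'e complex $(C,\varphi)$ concentrated in these degrees. Since $d-5\ge7$, it splits as a chain complex $C=C'\oplus C''$, with $C'$ in degrees $\le5$ and $C''$ in degrees $\ge d-5$. For degree reasons the equivalence $\varphi_0\colon C^{d-*}\to C$ is the direct sum of maps $(C')^{d-*}\to C''$ and $(C'')^{d-*}\to C'$. So both of these are equivalences.

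The projection $C\to C'$ sends $\varphi$ to zero, because $C'\otimes C'$ vanishes in degrees $>10$. Hence $(C\to C',(0,\varphi))$ is a symmetric pair. Its duality map is, up to suspension, the equivalence $(C')^{d-*}\to C''$. So it is a null-cobordism of $(C,\varphi)$.
\end{proof}

By (L1), $H_j(T;\Q)$ is an $\Aut(\pi)$-invariant summand of $L_d(\Z\pi)\otimes\Q$. A positive multiple of its inclusion maps $H_j(T;\Z)$ into $L_d(\Z\pi)/\mathrm{torsion}$. Multiplication by the order of the torsion subgroup defines a natural map from this quotient to $L_d(\Z\pi)$. Altogether we obtain an $\Aut(\pi)$-equivariant homomorphism and an integer $k>0$ with
\begin{equation}\label{eq:theta}
\theta\colon H_j(T;\Z)\to L_d(\Z\pi),\qquad \lambda(\sym\theta(x))=kx .
\end{equation}

Wall's realization theorem \cite[Theorems~5.8, 6.5 and~10.5]{Wall99} provides a normal bordism $B_x\to P\times[0,1]$ with surgery obstruction $\theta(x)$, from the identity of $P$ to a simple homotopy equivalence
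\[
f_x\colon P_x\to P .
\]
The class of $f_x$ in the smooth structure set depends only on $\theta(x)$. We use $f_x$ to orient $P_x$ and to identify $\pi_1(P_x)$ with $\pi$.

Put $Z_x=N\cup_PB_x$. There is a degree one normal map
\[
G_x\colon(Z_x,P_x)\to(N,P)
\]
which restricts to $f_x$ and has surgery obstruction $\theta(x)$. In particular $Z_x$ and $P_x$ are stably parallelizable, and $f_x$ is tangential.

\begin{proposition}\label{prop:inv}
Let $f\colon P_x\to P_y$ be a homeomorphism of degree $\varepsilon=\pm1$ which induces $\psi\in\Aut(\pi)$. Then $\psi\in\Gamma$ and $\psi x=\varepsilon y$.
\end{proposition}

\begin{proof}
Choose a self-homotopy equivalence $e$ of $P$ with $e\circ f_x\simeq f_y\circ f$. It induces $\psi$, so $\psi\in\Gamma$ by Theorem~\ref{thm:real}.

Consider the closed topological manifold $Z=Z_x\cup_fZ_y$ and the Poincar\'e complex $Z'=N\cup_eN$, the latter formed as a double mapping cylinder. Orient both by their first pieces, so that the second pieces carry $-\varepsilon$ times their own orientations. Map $Z'$ to $T$ by a map which induces $\psi$ on the fundamental group of the first piece and the identity on that of the second.

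The maps $G_x$ and $G_y$, together with the homotopy $e\circ f_x\simeq f_y\circ f$ on a collar, give a degree one map $Z\to Z'$. Let $\kappa\colon Z\to T$ be the resulting map. Since $Z\to Z'$ is a homotopy equivalence on the separating collar, its symmetric kernel is the direct sum of the kernels of the two pieces. By (L2),
\[
\sigma(Z)-\sigma(Z')=\sym\bigl(\psi_*\theta(x)-\varepsilon\theta(y)\bigr).
\]
Up to homotopy, $Z'$ arises from $N\simeq X$ by attaching the dual handles of the other copy of $N$, and these have index $\ge d-5$. So $\sigma(Z')=0$ by Lemma~\ref{lem:gap}. Write $d-j=4i$; then $i\ge1$. Using (L1) and \eqref{eq:theta} we get
\begin{equation}\label{eq:key}
k(\psi x-\varepsilon y)=\kappa_*\bigl(\mathcal L_i(Z)\cap[Z]\bigr)\quad\text{in }H_j(T;\Q).
\end{equation}

The class $\mathcal L_i(Z)\in H^{4i}(Z;\Q)$ restricts to zero on the stably parallelizable manifolds $Z_x$ and $Z_y$. By the Mayer--Vietoris sequence it is the coboundary of a class $u\in H^{4i-1}(P_y;\Q)$. Hence $\mathcal L_i(Z)\cap[Z]$ is, up to sign, the image of $u\cap[P_y]\in H_j(P_y;\Q)$. But $\kappa|_{P_y}$ factors up to homotopy through $N\simeq X$, and $\dim X\le5<j$. So the right side of \eqref{eq:key} vanishes. As $H_j(T;\Z)$ is torsionfree, $\psi x=\varepsilon y$.
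\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orb}]
(a) If $f_x$ and $f_y$ define the same element of $\Stop(P)$, there is a homeomorphism $f\colon P_x\to P_y$ with $f_y\circ f\simeq f_x$. It has degree one and induces the identity on $\pi$. So $x=y$ by Proposition~\ref{prop:inv}.

\smallskip\noindent
(b) If $P_x$ and $P_y$ are homeomorphic, then $y\in\pm\Gamma x$ by Proposition~\ref{prop:inv}.

Conversely let $y=\varepsilon hx$ with $h\in\Gamma$ and $\varepsilon=\pm1$. Theorem~\ref{thm:real} and the reflection give a diffeomorphism $\Phi$ of $P$ of degree $\varepsilon$ which induces $h$. Compose $B_x\to P\times[0,1]$ with $\Phi\times\mathrm{id}$, multiply the orientation of $B_x$ by $\varepsilon$, and reparametrize its lower end by $\Phi$. The result is a normal bordism from the identity to $\Phi\circ f_x$ with surgery obstruction $\varepsilon h_*\theta(x)=\theta(y)$. So $\Phi\circ f_x$ and $f_y$ define the same element of the smooth structure set, and $P_x$ is diffeomorphic to $P_y$.

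\smallskip\noindent
(c) Let $U\subseteq\mathbb R^n$ be a smooth regular neighborhood of a finite $2$-complex $K$ with fundamental group $\pi$. Wall realization relative to the boundary gives a normal bordism $B\to U\times[0,1]$ with obstruction $\theta(x_0)$. It is the identity on $U\times\{0\}\cup\partial U\times[0,1]$, and its upper end is a simple homotopy equivalence $U'\to U$ with $\partial U'=\partial U$. Fix smooth triangulations of $P$, $U$ and $U'$, the last two agreeing on the boundary. These are finite data which do not depend on $\psi$.

Let $\psi\in\Aut(\pi)$ be given. By general position there is an embedding $K\to P$ inducing $\psi$. A smooth regular neighborhood of its image is a stably parallelizable thickening of $K$, and so it is diffeomorphic to $U$ compatibly with the maps from $K$. Using the reflection if necessary, and the uniqueness of smooth triangulations, we conclude that there is an orientation preserving PL embedding $\iota\colon U\to P$ which induces $\psi$.

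Such an embedding can be found by an algorithm. Run through all injective simplicial maps between subdivisions of $U$ and $P$ with rational vertices, and test the orientation and the induced map on $H_1$. The search ends, since the vertices of a subdivision can be moved slightly within their carriers to rational points. Now one can write down a triangulation of
\[
\bigl(P\smallsetminus\iota(\operatorname{int}U)\bigr)\cup_{\partial U}U' .
\]
This manifold is the upper end of the PL normal bordism obtained from $P\times[0,1]$ by replacing $\iota(U)\times[0,1]$ with $B$. The surgery obstruction of this bordism is $\psi_*\theta(x_0)=\theta(\psi x_0)$. The action of $L_d(\Z\pi)$ on the PL structure set is well defined and compatible with the smooth one. Hence the manifold is PL homeomorphic to $P_{\psi x_0}$.
\end{proof}

\section{Undecidability}\label{sec:und}

It remains to deduce Theorem~\ref{thm:main}.

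\begin{proof}[Proof of Theorem~\ref{thm:main}]
Identify $F$ with Sanov's free subgroup of $SL_2(\Z)$, which has the basis
\[
y_1=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad y_2=\begin{pmatrix}1&0\\2&1\end{pmatrix}.
\]
Let $R=M_2(\Z)\times M_2(\Z)$. Then $\pi\cong\Z^{16}$ and $F\times F\subseteq R^\times$. Following Mihailova \cite{Mi}, put
\[
\Gamma=\{(w,w')\in F\times F\mid w\text{ and }w'\text{ have the same image in }Q\}.
\]
If $r_1,\dots,r_m$ normally generate the kernel of $F\to Q$, then $\Gamma$ is generated by $(y_1,y_1)$, $(y_2,y_2)$ and the $(r_i,1)$. So Theorems~\ref{thm:real} and~\ref{thm:orb} apply.

We construct $x_0\in\Lambda^j\pi$ such that
\begin{equation}\label{eq:free}
g\in F\times F\ \text{ and }\ gx_0=\pm x_0\quad\Longrightarrow\quad g=1 .
\end{equation}
In terms of matrix units let
\[
\omega=E_{11}\wedge E_{12}+E_{21}\wedge E_{22}\in\Lambda^2M_2(\Z).
\]
It lies in the tensor product $\Z^2\otimes\Z^2$ of the two columns, where it corresponds to the identity matrix. A matrix $g_0$, acting by left multiplication, sends it to the tensor corresponding to $g_0g_0^t$. So if $g_0\in F$ preserves the line $\Q\omega$, then $g_0$ is orthogonal. It then has finite order and hence is trivial.

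The $R^\times$-invariant decomposition $\pi=M_2(\Z)\oplus M_2(\Z)\oplus R$ gives an invariant summand
\[
\Lambda^2M_2(\Z)\otimes\Lambda^2M_2(\Z)\otimes\Lambda^{j-4}R\ \subseteq\ \Lambda^j\pi .
\]
Since $j-4\le5$ and $R$ has rank $8$, we can choose $0\ne\omega'\in\Lambda^{j-4}R$. Put $x_0=\omega\otimes\omega\otimes\omega'$. If $g=(g_1,g_2)$ sends this non-zero pure tensor to $\pm x_0$, then $g_1$ and $g_2$ both preserve $\Q\omega$. This proves \eqref{eq:free}.

Define
\[
M_w=P_{(w,1)x_0}\qquad\text{for }w\in F .
\]
Assertions (a) and (b) follow from the construction of the $f_x$ and Theorem~\ref{thm:orb}~(c). By Theorem~\ref{thm:orb}~(b), the manifolds $M_w$ and $M_{w'}$ are homeomorphic if and only if they are diffeomorphic, and this happens if and only if
\[
h(w,1)x_0=\pm(w',1)x_0\qquad\text{for some }h\in\Gamma .
\]
By \eqref{eq:free} this equation is equivalent to $h=(w'w^{-1},1)$. Such an $h$ lies in $\Gamma$ precisely when $w$ and $w'$ have the same image in $Q$. This proves (c).

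By the theorems of Novikov--Boone and Higman--Neumann--Neumann there is a finitely presented group $Q$ on two generators with unsolvable word problem \cite[Chapter~IV]{LS}. For this $Q$, an algorithm which recognizes $M_1$ within its homotopy type would, applied to the manifolds $M_w$, solve the word problem. So no such algorithm exists.
\end{proof}

\end{document}
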